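\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\length}{Length}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{ques}{Question}
\newtheorem*{rem}{Remark}
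\newtheorem*{rems}{Remarks}

\begin{document}

\title[Concentration of measure]{Concentration of measure and Weil-Petersson geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sM_g$ be the moduli space of closed hyperbolic surfaces of genus $g$, with the Weil-Petersson probability measure. We show that any two subsets of measure $e^{-o(g)}$ contain two surfaces which are isometric outside subsurfaces of area and boundary length $o(g)$. As an application, the spaces $\sM_g$, rescaled to have Weil-Petersson diameter one, form a L\'evy family: Lipschitz functions are almost constant outside sets of exponentially small measure. We also show that the distance between two random surfaces, and the Cheeger constant of a random surface, are asymptotically deterministic.
\end{abstract}

\maketitle

\textbf{Notations.}
\begin{enumerate}
\item The letter $C$ denotes a positive universal constant, which may change from line to line. We write $f_1\prec f_2$ if $f_1\leq Cf_2$, and $f_1\asymp f_2$ if $f_1\prec f_2\prec f_1$. Constants in $O(\cdot)$ are universal.
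\item We set $N=2g-2$, and $t_+=\max\{t,0\}$. The total mass of a measure $\mu$ is $|\mu|$.
\end{enumerate}

\section{Introduction}

Let $\sM_g$ $(g\geq2)$ be the moduli space of closed hyperbolic surfaces of genus $g$. We endow it with the Weil-Petersson distance $\dist_{wp}$ and with the Weil-Petersson volume, normalized to be a probability measure $\Prob$. The large genus behavior of its volume \cite{Mir13,MZ15}, inradius \cite{Wu19}, minimal holomorphic sectional curvature \cite{Wu23} and diameter \cite{CP12,Wu26} has been studied in detail. In this paper we study how the volume is distributed, and we prove that it concentrates.

A \emph{common subsurface} of $X,Y\in\sM_g$ is a compact subsurface $R\subset X$ with geodesic boundary, possibly empty or disconnected, together with an orientation preserving isometric embedding of $R$ into $Y$. We define the \emph{defect} of $X$ and $Y$ by
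\[\df(X,Y):=\inf_R\big(\Area(X\setminus R)+\length(\partial R)\big).\]
The trivial bound is $\df(X,Y)\leq 2\pi N$. We prove

\begin{theorem}[Concentration]\label{main}
There is a universal constant $\alpha>0$ with the following property. Let $\eta\geq g^{-1/1000}$, and let $\sA,\sB\subset\sM_g$ be Borel sets of probability at least $e^{-\eta g}$. Then there exist $X\in\sA$ and $Y\in\sB$ such that
\[\df(X,Y)\prec\eta^{\alpha}g.\]
\end{theorem}

\begin{rems}
\begin{enumerate}
\item[(i).] If a Borel function $f$ satisfies $|f(X)-f(Y)|\leq\df(X,Y)$, and $\med f$ is its median, then Theorem \ref{main} gives
\[\Prob\{|f-\med f|\geq C\eta^\alpha g\}\leq2e^{-\eta g}.\]
For random regular graphs the analogous inequality, for functions which change little when a few edges are switched, is a basic tool \cite{Wor99}. Its proof uses the independence built into the configuration model. As far as we know, no such inequality was available for the Weil-Petersson measure.
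\item[(ii).] In Riemannian geometry, concentration usually comes from positive Ricci curvature \cite{GM83}. The Weil-Petersson Ricci curvature is negative and is not bounded below; see \cite{Wu23}.
\end{enumerate}
\end{rems}

\subsection{Application to Weil-Petersson distance}
Cavendish and Parlier \cite{CP12} proved $\sqrt g\prec\diam(\sM_g)\prec\sqrt g\ln g$. The problem of the true order, recalled in \cite{Wu23}, was recently solved by Wu \cite{Wu26}: it is $\sqrt g\ln g$. The next result says that a Lipschitz function sees only a polynomially small fraction of this diameter.

\begin{theorem}[L\'evy property]\label{levy}
For any $1$-Lipschitz function $f$ on $(\sM_g,\dist_{wp})$ and any $\eta\geq g^{-1/1000}$,
\[\Prob\big\{|f-\med f|\geq C\eta^{\alpha/2}\sqrt g\ln g\big\}\leq2e^{-\eta g}.\]
In particular, there is a universal $c>0$ such that $|f-\med f|\prec g^{\frac12-c}$ outside a set of probability $2\exp(-g^{0.999})$.
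\end{theorem}

So the moduli spaces form a L\'evy family in the sense of Gromov and Milman \cite{GM83}, whether the distance is divided by the diameter or only by $\sqrt g$. Together with \cite{CP12,Wu26} we obtain

\begin{corollary}\label{two}
There are numbers $D_g\asymp\sqrt g\ln g$ such that two independent random surfaces $X,Y\in\sM_g$ satisfy
\[\dist_{wp}(X,Y)=D_g+O(g^{\frac12-c})\]
with probability at least $1-4\exp(-g^{0.999})$.
\end{corollary}

\begin{rem}
Our exponents are not optimal, and we do not obtain a spectral gap for $\sM_g$. In the other direction, $g^{\frac12-c}$ in Theorem \ref{levy} cannot be replaced by $o(1)$. Indeed, the square root of the systole is uniformly Lipschitz \cite{Wu19,Wu23}, and the systole has a non-degenerate limit law \cite{MP19}.
\end{rem}

\begin{ques}
Are the variances of $1$-Lipschitz functions on $\sM_g$ bounded independently of $g$?
\end{ques}

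\subsection{Application to Cheeger constants}
The \emph{Cheeger constant} $h(X)$ is the infimum of $\length(\partial\Omega)/\Area(\Omega)$ over domains $\Omega\subset X$ of at most half the total area. Mirzakhani \cite{Mir13} proved that it is bounded away from $0$ with probability tending to $1$. Budzinski, Curien and Petri \cite{BCP22} proved that $h\leq\frac2\pi+o(1)$ on all of $\sM_g$. We show that it does not fluctuate between these bounds.

\begin{theorem}\label{cheeger}
Let $h_g$ be the median of $h$ on $\sM_g$. There is a universal $c>0$ such that
\[\lim_{g\to\infty}\Prob\{X\in\sM_g;\ |h(X)-h_g|\leq g^{-c}\}=1.\]
\end{theorem}

We do not know whether $h_g$ converges.

\subsection{Strategy of the proof}
We use the McShane-Mirzakhani identity \cite{Mir07} to uncover a surface one pair of pants at a time. We compare this process with a model in which each pair of pants is a band joining two independent uniform points of the current boundary. The total weight of the model can be computed, and to exponential order it equals the volume of $\sM_g$ found by Mirzakhani and Zograf \cite{MZ15}. Hence the two processes have small relative entropy, even after conditioning on $\sA$ or on $\sB$. We then run the two conditioned processes side by side and attach the same band to both at almost every step.

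Several ideas are borrowed. Peeling is a standard tool for random maps \cite{Cur23}, and was applied to random gluings of polygons in \cite{BCP19}. Aggarwal \cite{Agg21} compared the recursion for intersection numbers with a random walk. The function $\sin2\pi\theta$ below is the one in the spectral curve of Eynard and Orantin \cite{EO07}. The method of deducing concentration from entropy by a step by step coupling is due to Marton \cite{Mar96}.

\subsection*{Plan of the paper.}
Section \ref{s-pre} collects the known results that we use. The peeling process is defined in Section \ref{s-peel} and is compared with the model in Section \ref{s-ent}. In Section \ref{s-trans} we study how to attach the same band to a surface and to a subsurface. Theorem \ref{main} is proved in Section \ref{s-main}. Theorem \ref{levy} and Corollary \ref{two} are proved in Section \ref{s-wp}, and Theorem \ref{cheeger} in Section \ref{s-ch}.

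\section{Notations and Preliminaries}\label{s-pre}

\subsection{Weil-Petersson volumes}
By Wolpert's formula, the volume form is a constant multiple of $\prod d\ell\,d\tau$ in the Fenchel-Nielsen coordinates of any pants decomposition. We take this constant to be $1$. Let $V_{h,n}(x_1,\dots,x_n)$ be the volume of the moduli space of surfaces of genus $h$ with boundary lengths $x_i$. Put $V_{h,n}=V_{h,n}(0,\dots,0)$, $V_g=V_{g,0}$ and $k=2h-2+n$. By \cite[Theorem 1.2]{MZ15} and \cite[Lemma 3.2]{Mir13},
\begin{gather}
V_g\asymp\frac{(N-1)!\,(4\pi^2)^N}{\sqrt N},\label{vol}\\
V_{h,n}\prec\frac{(k-1)!\,(4\pi^2)^k}{\sqrt k},\qquad V_{h,n}(x_1,\dots,x_n)\leq e^{\sum x_i/2}\,V_{h,n}.\label{vol2}
\end{gather}
From \cite[Section 4]{Mir13} we use that $\Prob\{\ell_{sys}<r\}\prec r^2$ for small $r$, and that
\begin{equation}\label{typ}
\lim_{g\to\infty}\Prob\{\diam(X)\leq C\ln g\ \text{ and }\ h(X)\geq\tfrac1{20}\}=1.
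\end{equation}
Every $X\in\sM_g$ has a non-separating simple closed geodesic of length at most $C\ln g$ \cite{Par12}.

\subsection{The McShane-Mirzakhani identity}
Set
\[m(z)=2\ln(1+e^{-z/2}),\qquad D(a,x)=m(x-a)-m(x+a).\]
The function $\ln m$ is Lipschitz, and $D$ is odd in $a$. Consider a compact connected hyperbolic surface with geodesic boundary and $\chi\leq-2$, and a boundary component $\beta$ of length $a$. Mirzakhani \cite{Mir07} proved that
\begin{equation}\label{mcs}
a=\sum D(a,x+y)+\sum\tfrac12\big(D(a+b,x)+D(a-b,x)\big).
\end{equation}
The first sum is over the embedded pairs of pants bounded by $\beta$ and two interior geodesics, of lengths $x,y$. The second is over those bounded by $\beta$, another boundary component, of length $b$, and an interior geodesic, of length $x$.

For $0<\theta<\frac12$, an integration by parts and Euler's reflection formula give
\begin{equation}\label{M}
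M(\theta):=\frac12\int_\R m(z)e^{\theta z}\,dz=\frac{\pi}{\theta\sin2\pi\theta},\qquad\text{so}\qquad\int_0^{1/2}\frac{d\theta}{M(\theta)}=\frac1{4\pi^2}.
\end{equation}
Note that $M\geq1$ and $1/M(\theta)\asymp\theta^2(\frac12-\theta)$. Our argument depends on the fact that the same constant $4\pi^2$ occurs in \eqref{vol} and in \eqref{M}.

\subsection{Weil-Petersson distance}
The metric completion of $\sM_g$ is the Deligne-Mumford compactification, and its strata carry product Weil-Petersson metrics \cite{Mas76,Wol08}. The moduli space $\sM_{h,n}$ with labelled punctures satisfies
\begin{equation}\label{diam}
\diam(\sM_{h,n})\prec\sqrt k\ln(k+1),\qquad k=2h-2+n.
\end{equation}
Indeed, every point is within this distance of a maximally noded surface \cite[Lemma 3.2]{CP12}. That surface is within $C\sqrt k$ of a thick surface whose pants curves have length $1$ \cite[Section 4]{Wol08}. Finally, the thick part has Teichm\"uller diameter $O(\ln(k+1))$ \cite{RT13}, and $\dist_{wp}$ is at most $C\sqrt k$ times the Teichm\"uller distance.

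\subsection{Relative entropy}
For a probability measure $\mu$ and a measure $\nu$ with $|\nu|\leq1$, let $H(\mu|\nu)=\int\ln\frac{d\mu}{d\nu}\,d\mu\geq0$. We use the chain rule for $H$, and the inequalities of Pinsker and Gibbs:
\begin{equation}\label{pin}
|(\mu-\nu)_+|\leq\sqrt{H(\mu|\nu)},\qquad\int\phi\,d\mu\leq H(\mu|\nu)+\ln\int e^\phi\,d\nu.
\end{equation}

\section{Peeling a hyperbolic surface}\label{s-peel}

A \emph{piece} is a compact connected oriented hyperbolic surface $S$ with non-empty geodesic boundary. In Sections \ref{s-peel} and \ref{s-ent} we also allow a parametrized circle, whose two sides count as boundary components. Let $L(S)$ be the length of $\partial S$, and $n(S)$ the number of its components.

A \emph{step} on $S$ glues to $S$ a hyperbolic surface $P$ with $\chi(P)=-1$. The boundary components of $P$ that are glued to $S$ are its \emph{inputs}, and the others are its \emph{outputs}. There are three kinds of steps, and each has a weight $W(P)$.
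\begin{enumerate}
\item A \emph{split} is a pair of pants with one input, of length $a$, and two outputs, of lengths $x,y$. Its weight is $D(a,x+y)$.
\item A \emph{merge} is a pair of pants with two inputs, of lengths $a,b$, and one output, of length $x$. Its weight is $D(a+b,x)$.
\item A \emph{cap} is a pair of pants or a one-holed torus with no output. Its weight is its total boundary length.
\end{enumerate}
Let $\Delta=\Delta(P)$ be the total output length minus the total input length. For splits and merges $W\leq m(\Delta)$. Define a measure on the set of steps by
\[K(S,dP)=\frac{W(P)}{L(S)}\,dP.\]
Here $dP$ is Lebesgue measure in the output lengths and the input twists. For a torus it also includes the Weil-Petersson measure of the torus. A split is counted once, so that $dP=\frac12\,dx\,dy\,d\tau$ if the outputs are ordered.

\subsection{The peeling process}
Let $\sM_g(S)$ be the space of surfaces $X\in\sM_g$ with an isometric embedding of $S$. It carries the measure $\vol_S$ which is the product of $d\tau$ over the components of $\partial S$ and of $d\ell\,d\tau$ over the curves of a pants decomposition of $X\setminus S$. By Wolpert's formula, this does not depend on the decomposition.

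Fix $X\in\sM_g(S)$, and sum \eqref{mcs} over the boundary components of $X\setminus S$, treating the components with $\chi=-1$ as caps. The terms $D(a-b,x)$ cancel in pairs. So the weights of the steps contained in $X$ add up to $L(S)$. To \emph{peel} $X$ once is to choose one of these steps with probability $W(P)/L(S)$.

\begin{lemma}\label{markov}
Give $X$ the measure $\vol_S$ and peel it once. Then the pair $(P,X)$ has the measure $K(S,dP)\vol_{S\cup P}(dX)$.
\end{lemma}
\begin{proof}
A point of $\sM_g(S)$ together with a step contained in it is the same thing as a step $P$ together with a point of $\sM_g(S\cup P)$. In a pants decomposition adapted to $P$, the measure $\vol_S$ is $dP\,\vol_{S\cup P}$. Now multiply by $W(P)/L(S)$.
\end{proof}

When $S\cup P$ is closed, $\vol_{S\cup P}$ means the unit mass at this surface.

\subsection{Bands}
The \emph{core} of a split or merge is its simple orthogeodesic which joins the input to itself, or joins the two inputs. Let $p,q\in\partial S$ be the feet of the core, let $t$ be its length, and put $z=4\ln\sinh\frac t2$. The step is determined by the \emph{triple}
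\[w=(p,q,z)\in\partial S\times\partial S\times\R,\]
which we identify with $(q,p,z)$. For a split, let $s,s'$ be the lengths of the two arcs into which $p,q$ divide the input. The formulas for right-angled pentagons and hexagons \cite[Chapter 2]{Bus92} give, for a split and for a merge respectively,
\begin{gather}
\cosh\tfrac x2=e^{z/4}\sinh\tfrac s2,\qquad\cosh\tfrac y2=e^{z/4}\sinh\tfrac{s'}2,\label{split}\\
\cosh\tfrac x2=2e^{z/2}\sinh\tfrac a2\sinh\tfrac b2-\cosh\tfrac{a-b}2.\label{merge}
\end{gather}
Conversely, a triple comes from a step whenever the right hand sides exceed $1$.

For an arbitrary triple put $\sigma=\min\{s,s'\}$ if $p,q$ lie on the same component of $\partial S$, and $\sigma=\min\{a,b\}$ otherwise. Set
\[\rho(w)=e^{-\sigma}(1+e^{-z/2}).\]
We call $w$ \emph{regular} if $\rho(w)\leq c_0$, where $c_0>0$ is a small universal constant. We also fix $r_0=\frac1{10}$.

\begin{lemma}\label{band}
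Let $S$ be a piece, $L=L(S)$ and $n=n(S)$.
\begin{enumerate}
\item Every regular triple comes from a step. On the set of regular triples,
\[\Delta=z+O(\rho),\qquad K(S,dP)=(1+O(\rho))\,\frac{m(z)}{2L}\,dp\,dq\,dz.\]
\item For each $z$, $\ \iint\min\{1,\rho\}\,dp\,dq\prec nL(1+|z|)$.
\item In any split or merge, the part of the core within distance $r_0$ of the outputs has length $O(1+|\Delta|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For a split, \eqref{split} gives $x=s+\frac z2+O(\rho)$, $y=s'+\frac z2+O(\rho)$ and $e^{-x},e^{-y}\prec\rho$. Since $s+s'=a$, differentiating \eqref{split} gives
\[\frac{\partial(x,y)}{\partial(s,z)}=\frac{\coth\frac s2+\coth\frac{s'}2}{2\tanh\frac x2\tanh\frac y2}=1+O(\rho).\]
For a merge, \eqref{merge} gives $x=a+b+z+O(\rho)$ and $dx/dz=1+O(\rho)$. The feet serve as twist parameters. So in both cases $dP=(\frac12+O(\rho))\,dp\,dq\,dz$, where $(p,q)$ runs over ordered pairs. Finally $0\leq m(\Delta)-W\leq2e^{-\sigma-\Delta/2}\prec\rho\,m(\Delta)$, and $m(\Delta)=(1+O(\rho))m(z)$.

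(2) Let $\phi(s)=\min\{1,e^{-s}(1+e^{-z/2})\}$. Then $\int_0^\infty\phi$ and $\sup_ss\phi(s)$ are both $O(1+|z|)$. The pairs on a common component contribute at most $2L\int_0^\infty\phi$. The other pairs contribute at most $2L\sum a\phi(a)$, summed over the $n$ boundary lengths.

(3) We may assume $z\geq0$. For a split, \eqref{split} and the addition formula give $e^{z/4}\sinh\frac a2\prec\cosh\frac x2\cosh\frac y2$. Hence $t\leq|\Delta|+2(\ln\frac1a)_++C$. For a merge, \eqref{merge} gives $t\leq|\Delta|+(\ln\frac1a)_++(\ln\frac1b)_++C$. By the Collar Lemma, an input of length $a<1$ is at distance at least $\ln\frac1a$ from the outputs. So, up to a bounded error, the logarithmic terms are spent farther than $r_0$ from the outputs.
\end{proof}

For $0<\theta<\frac12$, the \emph{model step} on $S$ is the probability measure on triples
\[\nu_\theta(S)=\frac{dp\,dq}{L(S)^2}\cdot\frac{m(z)e^{\theta z}}{2M(\theta)}\,dz.\]
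Under this measure
\begin{equation}\label{mom}
\E z^2\prec\omega(\theta)^2,\qquad\text{where}\quad\omega(\theta):=\frac1\theta+\frac1{\frac12-\theta}.
\end{equation}

\section{An entropy bound}\label{s-ent}

Theorem \ref{main} is trivial when $\eta$ is bounded below. So until the end of Section \ref{s-main} we assume that $\eta\geq g^{-1/1000}$ is smaller than a suitable universal constant. In particular $g$ is large.

Let $\Prob(\sA)\geq e^{-\eta g}$. The surfaces in $\sA$ with systole at least $e^{-g}$ have probability at least $\frac12e^{-\eta g}$. Sample $X$ from $\Prob$ conditioned on this set. Let $S_0$ be its shortest non-separating simple closed geodesic, with a uniformly random origin and orientation. Its length $\ell$ lies in $[e^{-g},C\ln g]$. Peel $X$ repeatedly. This gives steps $P_0,\dots,P_{N-1}$ and surfaces $S_{k+1}=S_k\cup P_k$, with $S_N=X$. Write $L_k=L(S_k)$, $n_k=n(S_k)\leq2g$ and $\Delta_k=\Delta(P_k)$.

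Let $Q$ be the law of $(\ell,P_0,\dots,P_{N-1})$, and let $Q_k$ be the conditional law of $P_k$ given the past. The measure $d\ell\,d\tau$ on a geodesic, together with a uniform origin, is $d\ell/\ell$ times the twist measures of its two sides. So Lemma \ref{markov} gives
\begin{equation}\label{dom}
Q\leq\frac{2e^{\eta g}}{V_g}\,\frac{d\ell}{\ell}\prod_{k=0}^{N-1}K(S_k,dP_k).
\end{equation}

\subsection{Tilted kernels}
Put $B=g^{9/10}$ and $\ell_0=g^{1/100}$. Call a boundary component \emph{short} if its length is less than $\ell_0$. Let $j=j(P)$ be the number of short outputs minus the number of short inputs. Let $K^\circ_\theta$ be the restriction of $e^{\theta\Delta}K$ to splits and merges, and put
\[\widetilde K_\theta=e^{\theta\Delta}\,g^{2j/5}\,e^{j_+}\,K.\]
The factor $g^{2j/5}$ telescopes along the process and suppresses the caps. The factor $e^{j_+}$ will control the number of boundary components.

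\begin{lemma}\label{mass}
Let $\frac\eta2\leq\theta\leq\frac12-\eta$, $n(S)\leq2g$ and $L=L(S)$. Then
\[|K^\circ_\theta|\leq M(\theta)L+\tfrac B2,\qquad|(\widetilde K_\theta-K^\circ_\theta)_+|\leq\tfrac B2.\]
In particular $|\widetilde K_\theta|\leq M(\theta)(L+B)$.
\end{lemma}
\begin{proof}
The splits of a component of length $a$ contribute to $|K_\theta^\circ|$ at most
\[\frac a{2L}\int_\R(a+\Delta)_+\,m(\Delta)e^{\theta\Delta}\,d\Delta\leq\frac{a^2}LM(\theta)+\frac{Ca}{L\eta^2}.\]
The merges of two given components contribute at most $2abM(\theta)/L$. The total is at most $M(\theta)L+C\eta^{-2}$, which proves the first bound.

The measure $\widetilde K_\theta$ exceeds $K^\circ_\theta$ only on caps and on steps with $j>0$. We distinguish four cases.

\emph{Case-1: splits with $j>0$.} One output is short and $j\leq2$. So the mass is $O(g^{4/5}\ell_0M(\theta))=O(g^{4/5}\ell_0\eta^{-2})$.

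\emph{Case-2: merges with $j>0$.} Here $a,b\geq\ell_0>x$, so $\Delta\leq-\frac{a+b}2$. Since $\theta\ell_0\geq g^{1/200}$, the mass is $O(1)$.

\emph{Case-3: caps which are pairs of pants.} Let $\phi(a)$ be $g^{-2/5}e^{-\theta a}$ for $a<\ell_0$, and $e^{-\theta a}$ otherwise. Then $a\phi(a)\prec\eta^{-1}g^{-2/5}$ for all $a$. The mass is a sum over triples of components,
\[\sum\frac{a_1+a_2+a_3}L\prod_{i=1}^3a_i\phi(a_i)\prec g^2\eta^{-3}g^{-6/5}=g^{4/5}\eta^{-3}.\]

\emph{Case-4: caps which are tori.} Since $V_{1,1}(a)\prec1+a^2$, the mass is at most $CL^{-1}\sum a^2(1+a^2)e^{-\theta a}\prec\eta^{-3}$.

All four contributions are $o(B)$.
\end{proof}

Now we choose the tilts. Let $\theta_0=\frac12-\eta$, and define $\theta_k$ by
\[4\pi^2N\int_{\theta_k}^{\theta_0}\frac{d\theta}{M(\theta)}=k\]
as long as $\theta_k\geq\eta$, say for $k\leq k_*$. By \eqref{M} we have $0<N-k_*\prec\eta^2g$. For $k_*<k<N$ put $\theta_k=\theta_{k-1}-\frac\eta{2N}$, so that always $\theta_k\geq\frac\eta2$. Set
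\[\Lambda_k=\frac1{\theta_{k-1}-\theta_k}\quad(k\geq1),\qquad\mu_k=\frac{\widetilde K_{\theta_k}(S_k,\cdot)}{M(\theta_k)(L_k+B)},\qquad H_k=H(Q_k|\mu_k).\]
By Lemma \ref{mass}, $|\mu_k|\leq1$. Let $J=\sum_kj(P_k)_+$ and $\psi(y)=y-1-\ln y\geq0$.

\begin{proposition}\label{entropy}
With $y_k=(L_k+B)/\Lambda_k$, we have
\[\sum_{k=0}^{N-1}\E H_k+\sum_{k=1}^{N-1}\E\psi(y_k)+\E J\prec\eta g.\]
\end{proposition}
\begin{proof}
Since $S_N$ is closed, $\sum_kj(P_k)\geq-2$, and summation by parts gives
\[\sum_{k=0}^{N-1}\theta_k\Delta_k=-\theta_0L_0+\sum_{k=1}^{N-1}\frac{L_k}{\Lambda_k}.\]
As $L_0\prec\ln g$, it follows that
\[\prod_{k=0}^{N-1}K(S_k,dP_k)\leq g^Ce^{-J}\prod_{k=1}^{N-1}\Big(M(\theta_k)(L_k+B)e^{-L_k/\Lambda_k}\Big)\prod_{k=0}^{N-1}\mu_k(dP_k).\]
The factor in parentheses equals $M(\theta_k)\Lambda_k\exp(-1-\psi(y_k)+B/\Lambda_k)$, and $\sum B/\Lambda_k\leq B\leq\eta g$.

For $k\leq k_*$, the mean value theorem and the bound $|(\ln M)'|\prec\eta^{-1}$ give
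\[M(\theta_k)\Lambda_k\leq4\pi^2N\exp\big(C\eta^{-1}(\theta_{k-1}-\theta_k)\big).\]
For the remaining $O(\eta^2g)$ indices, $M(\theta_k)\Lambda_k\prec N\eta^{-3}$. By Stirling's formula and \eqref{vol},
\[\prod_{k=1}^{N-1}\frac{M(\theta_k)\Lambda_k}e\leq\Big(\frac{4\pi^2N}e\Big)^Ne^{C\eta g}\leq V_g\,e^{C\eta g}.\]
Let $\lambda$ be the probability measure proportional to $d\ell/\ell$ on $[e^{-g},C\ln g]$. Then \eqref{dom} yields
\[Q\leq\exp\Big(C\eta g-J-\sum\psi(y_k)\Big)\,\lambda(d\ell)\prod\mu_k(dP_k).\]
Take the $Q$-expectation of the logarithm of the density of $Q$ with respect to $\lambda\prod\mu_k$. By the chain rule it is at least $\sum\E H_k$, and the proposition follows.
\end{proof}

\subsection{Comparison with the model}
Let $\eps=\eta^\alpha$, where $0<\alpha\leq\frac1{100}$ will be chosen in Section \ref{s-main}. We take $\eta$ so small that $\eps$ is small too. The implied constants below do not depend on $\alpha$. Put
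\[I=\{k;\ \eps\leq\theta_k\leq\tfrac12-\eps\},\qquad\omega_k=\omega(\theta_k).\]
For $k\in I$ we have $\omega_k\prec\eps^{-1}$ and
\begin{equation}\label{Lam}
\eps^2g\prec\Lambda_k\asymp g\,\theta_k^2(\tfrac12-\theta_k).
\end{equation}
We have $|y-1|\prec\sqrt{\psi(y)}+\psi(y)$ and $n_k\leq2+J+L_k/\ell_0$. So Proposition \ref{entropy} and the Cauchy-Schwarz inequality give
\begin{equation}\label{profile}
\sum_{k\in I}\E\big(|L_k-\Lambda_k|+n_k\big)\prec\sqrt\eta\,g^2.
\end{equation}
By Markov's inequality and \eqref{Lam},
\begin{equation}\label{low}
\sum_{k\in I}Q\{L_k<\tfrac12\Lambda_k\}\prec\eps^{-2}\sqrt\eta\,g.
\end{equation}

\begin{proposition}\label{model}
For $k\in I$ one can couple $P_k$, conditionally on the past, with a triple $w=(p,q,z)$ of law $\nu_{\theta_k}(S_k)$ so that the following holds. Outside an event $F_k$, the triple $w$ is regular and $P_k$ is its step. Moreover the variables $\zeta_k=(\omega_k+|\Delta_k|+|z|)\mathbf 1_{F_k}$ satisfy
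\[\sum_{k\in I}\E\zeta_k\prec\eps^{-4}\eta^{1/4}g.\]
\end{proposition}
\begin{proof}
Let $\nu$ be the restriction of $\nu_{\theta_k}(S_k)$ to the regular triples. Let $\mu^\circ=K^\circ_{\theta_k}/\big(M(\theta_k)(L_k+B)\big)$. By Lemma \ref{band}(1),
\[\mu^\circ\geq(1-C\rho)\frac{L_k}{L_k+B}\,\nu.\]
Since $|\mu^\circ|\leq1$, Lemma \ref{band}(2) and \eqref{mom} give $|(\mu^\circ-\nu)_+|\prec(B+\omega_kn_k)/L_k$. Lemma \ref{mass} gives $|(\mu_k-\mu^\circ)_+|\leq B/L_k$. By \eqref{pin},
\[|(Q_k-\nu)_+|\prec\sqrt{H_k}+\frac{B+\omega_kn_k}{L_k}.\]
There is a coupling in which the conditional probability of $F_k$ equals the left hand side. Let $\pi_k$ be the unconditional probability of $F_k$. By Proposition \ref{entropy} and \eqref{Lam}--\eqref{low},
\[\sum_{k\in I}\pi_k\prec\eps^{-3}\sqrt\eta\,g.\]

By \eqref{mom}, $\E(\omega_k+|z|)\mathbf 1_{F_k}\prec\eps^{-1}\sqrt{\pi_k}$. Lemma \ref{mass}, applied with $\theta_k\pm\frac\eps2$, gives $\int e^{\eps|\Delta|/2}d\mu_k\prec1$. Put $T=\frac2\eps\ln\frac1\eta$ and apply \eqref{pin} to $\phi=\frac\eps2(|\Delta|-T)_+$. We get
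\[\E|\Delta_k|\mathbf 1_{F_k}\leq T\pi_k+\E(|\Delta_k|-T)_+\leq T\pi_k+\frac2\eps(\E H_k+C\eta).\]
Summing over $k$ and using the Cauchy-Schwarz inequality finishes the proof.
\end{proof}

\section{Attaching one band to two surfaces}\label{s-trans}

In this section $R\subset S$ are pieces of positive area. A component of $\partial R$ is allowed to be a component of $\partial S$. Let $Z$ be the closure of $S\setminus R$, and let $d=|\chi(Z)|$. Then
\begin{equation}\label{nR}
n(R)\leq n(S)+3d.
\end{equation}
We will use repeatedly that no point of the hyperbolic plane $\HH$ is within $2r_0$ of three disjoint half-planes.

A \emph{crossing} of $S$ is a geodesic arc of length at most $r_0$ which has both endpoints on $\partial S$ and is not contained in $\partial S$. A \emph{barrier} is a finite union $\Gamma\subset S$ of geodesic segments such that every crossing meets $R\cup\Gamma$. Define
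\[u(S,R)=|L(S)-L(R)|+\inf_\Gamma\length(\Gamma).\]
Clearly $u(R,R)=0$. First we consider steps which enlarge $S$ but not $R$.

\begin{lemma}\label{unmatched}
For any step $P$ on $S$, $\ u(S\cup P,R)\leq u(S,R)+C(1+|\Delta|)$.
\end{lemma}
\begin{proof}
A crossing of $S\cup P$ which meets $S$ contains a crossing of $S$. Any other crossing lies in $P$ and has its endpoints on the outputs. It meets the core, since cutting $P$ along the core leaves one annulus around each output. So we obtain a barrier for $S\cup P$ by adding to $\Gamma$ the part of the core described in Lemma \ref{band}(3).
\end{proof}

For $p\in\partial S$, follow the inward normal geodesic from $p$. If it reaches $R$ after a length at most $r_0$, let $e(p)$ be this length, and call this arc the \emph{connector} of $p$. Otherwise put $e(p)=1$. The next lemma says that most of $\partial S$ is very close to $\partial R$.

\begin{lemma}\label{close}
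For any $T\geq1$,
\[\int_{\partial S}\min\{1,Te(p)\}\,dp\prec u(S,R)+d\,(1+\ln T).\]
\end{lemma}
\begin{proof}
On $\partial S\cap\partial R$ we have $e=0$. From the other points the normal geodesic starts in $Z$, and we distinguish three cases.

\emph{Case-1: it stays in $Z$ for length $r_0$.} These normal segments cover each point at most twice. So their initial points have total length at most $2\Area(Z)/r_0\prec d$.

\emph{Case-2: it returns to $\partial S$ earlier, without meeting $R$.} Then it meets every barrier $\Gamma$. In the universal cover of $S$, a point is within $r_0$ of at most two boundary lines, and the orthogonal projections onto these lines are $1$-Lipschitz. So the initial points have total length at most $2\length(\Gamma)$.

\emph{Case-3: it is a connector.} Then it is homotopic to an orthogeodesic of $Z$ of length $e_0\leq r_0$. There are at most $3d$ such orthogeodesics, by the Collar Lemma for the double of $Z$. If $s$ is the signed distance along $\partial S$ from the foot of the orthogeodesic to $p$, then
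\begin{equation}\label{lambert}
\tanh e(p)=\tanh e_0\cosh s.
\end{equation}
Hence each orthogeodesic contributes $O(1+\ln T)$ to the integral.
\end{proof}

For a triple $w=(p,q,z)$ on $S$ put
\[\kappa(w)=\big(e(p)+e(q)\big)(1+e^{-z/4}).\]
When $\kappa(w)\leq c_0$, we define a triple $\widehat w$ on $R$ as follows. Place two copies of the universal cover of $S$ in $\HH$, preserving orientations, so that boundary lines $\beta_1$ and $\beta_2$ through lifts of $p$ and $q$ face each other. We require that their common perpendicular has these lifts as its feet, and has the length $t$ given by $z$. The connectors lead to lifts $\widehat\beta_1,\widehat\beta_2$ of $\partial R$, which lie behind $\beta_1,\beta_2$. The feet and the length of the common perpendicular of $\widehat\beta_1$ and $\widehat\beta_2$ define $\widehat w=(\widehat p,\widehat q,\widehat z)$.

\begin{lemma}\label{transfer}
On the set $\{\kappa\leq c_0\}$ the following hold.
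\begin{enumerate}
\item $\widehat z=z+O(\kappa)$.
\item The map $w\mapsto\widehat w$ is injective and preserves the measure $e^{z/2}\,dp\,dq\,dz$.
\item Suppose that $w$ comes from a step $P$ on $S$. Then $\widehat w$ comes from a step $\widehat P$ on $R$, and the inclusion $R\subset S$ extends to an isometric embedding $R\cup\widehat P\subset S\cup P$. Moreover,
\[u(S\cup P,R\cup\widehat P)\leq u(S,R)+|\Delta(P)-\Delta(\widehat P)|.\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{lambert}, the line $\widehat\beta_1$ is $O(e(p))$-close to $\beta_1$ at $p$, in position and in direction. The same holds at $q$. If $t\geq1$, the length and the feet of the common perpendicular therefore change by $O(\kappa)$.

If $t\leq1$, use the hyperboloid model centered at $p$. Represent $\beta_1,\beta_2$ by unit normal vectors $v_1,v_2$ pointing the same way. Then $v_1-v_2$ is $\pm2\sinh\frac t2$ times the midpoint of the common perpendicular. Passing to $\widehat\beta_1,\widehat\beta_2$ changes this vector by $O(e(p)+e(q))=O(\kappa t)$. So $\sinh\frac t2$ is multiplied by $1+O(\kappa)$, and the feet move by $O(\kappa)$.

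(2) Since the feet move by $O(\kappa)$, the line $\beta_1$ is within $r_0$ of $\widehat p$. It is the only lift of $\partial S$ with this property which equals $\widehat\beta_1$ or lies on its outer side. So $\widehat w$ determines $\beta_1$ and $\beta_2$, and hence $w$.

For fixed lines $\beta_i,\widehat\beta_i$ in the two copies, both $w$ and $\widehat w$ are coordinates for the element of $\mathrm{PSL}_2(\R)$ which positions the second copy relative to the first. The invariant measure on the geodesics disjoint from $\beta_1$ is $\sinh t\,dp\,dt$. So in either system of coordinates the Haar measure is
\[\sinh t\,dp\,dq\,dt=e^{z/2}\,dp\,dq\,dz.\]

(3) The two connectors are simple and disjoint, since an intersection point would be within $2r_0$ of three disjoint half-planes. Together with the core of $P$ they form a simple arc in $(S\cup P)\setminus R$ with endpoints on $\partial R$. Let $R^+$ be the union of $R$ and a neighborhood of this arc. Each complementary component adjacent to the arc contains an output of $P$. So it is neither a disk nor an annulus between two boundary components of $R^+$. Hence $R^+$ is isotopic to an embedded subsurface $R\cup\widehat P$ with geodesic boundary, where $\widehat P$ is a split or a merge. The core of $\widehat P$ is the orthogeodesic homotopic to our arc, so its triple is $\widehat w$.

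It remains to check that a barrier for $(S,R)$ is still a barrier. Let $\gamma$ be a crossing of $S\cup P$. If it meets $S$, it contains a crossing of $S$ and we are done. Otherwise it crosses the core of $P$. In the universal cover of $S\cup P$, a lift of $\gamma$ then separates the two lifts of $S$ at the ends of a lift of the core. These contain two lifts of $R$ which lie in a single lift of $R\cup\widehat P$. So $\gamma$ meets $R\cup\widehat P$.
\end{proof}

\begin{proposition}\label{couple}
Let $0<\theta<\frac12$ and $\omega=\omega(\theta)$. There is a coupling of $w=(p,q,z)$, of law $\nu_\theta(S)$, with $w^*=(p^*,q^*,z^*)$, of law $\nu_\theta(R)$, such that the following holds. Outside an event $F$, both triples are regular, $\kappa(w)\leq c_0$ and $w^*=\widehat w$. Let $\xi=\omega+|z|+|z^*|$ on $F$, and $\xi=|\Delta(P)-\Delta(\widehat P)|$ outside $F$. Then
\[\E\xi\prec\omega\min\Big\{1,\ \frac{u(S,R)+\omega\,(d+n(S))}{L(S)}\Big\}.\]
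\end{proposition}
\begin{proof}
Let $\delta$ be the fraction on the right. If $\delta\geq\frac12$, take $F$ to be the whole space and use \eqref{mom}. Otherwise $L(R)=(1+O(\delta))L(S)$ and $L(R)\asymp L(S)$.

The density of $\nu_\theta(S)$ with respect to $e^{z/2}\,dp\,dq\,dz$ is $L(S)^{-2}$ times a function of $z$ whose logarithm is uniformly Lipschitz. The same function occurs for $R$. Consider the measure $(1-C\kappa-C\delta)_+\,\nu_\theta(S)$, where $C\geq1/c_0$ is large. By Lemma \ref{transfer}, its image under $w\mapsto\widehat w$ is at most $\nu_\theta(R)$. Couple these two parts by $w^*=\widehat w$. Couple the remaining parts arbitrarily, and call this event $F^\circ$.

By Lemma \ref{close} and \eqref{mom},
\begin{equation}\label{kap}
\E\,(\omega+|z|)\min\{1,\kappa\}\prec\omega\delta.
\end{equation}
Hence $\E(\omega+|z|)\mathbf 1_{F^\circ}\prec\omega\delta$. The variables $z$ and $z^*$ have the same law, and they differ by $O(\kappa)$ outside $F^\circ$. So \eqref{kap} also gives $\E|z^*|\mathbf 1_{F^\circ}\prec\omega\delta$.

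Let $F$ be the union of $F^\circ$ and the event that $w$ or $w^*$ is not regular. By Lemma \ref{band}(2) and \eqref{nR},
\[\E\,(\omega+|z|)\min\{1,\rho(w)\}+\E\,(\omega+|z^*|)\min\{1,\rho(w^*)\}\prec\omega\delta.\]
Since $|z-z^*|\prec1$ outside $F^\circ$, this bounds the contribution of $F\setminus F^\circ$. Outside $F$ we have $\xi\prec\kappa(w)+\rho(w)+\rho(w^*)$, and the expectations of these terms have just been bounded.
\end{proof}

\section{Concentration of the Weil-Petersson measure}\label{s-main}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the process of Section \ref{s-ent} for $\sA$ and the one for $\sB$. We mark the second by primes. They end at surfaces $X\in\sA$ and $X'\in\sB$.

The number of indices with $\frac12-2\eps\leq\theta_k\leq\frac12-\eps$ is comparable to $\eps^2g$. The number with $\eps\leq\theta_k\leq2\eps$ is comparable to $\eps^3g$. By \eqref{profile} we may fix an index $k_0$ of the first kind and an index $k_1$ of the second kind such that
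\begin{equation}\label{ends}
\E\big(|L_k-\Lambda_k|+n_k\big)+\E\big(|L'_k-\Lambda_k|+n'_k\big)\prec\eps^{-3}\sqrt\eta\,g\qquad(k=k_0,k_1).
\end{equation}
By \eqref{M} and \eqref{Lam},
\begin{equation}\label{sizes}
k_0\asymp\eps^2g,\qquad N-k_1\prec\eps g,\qquad\Lambda_{k_0}+\Lambda_{k_1}\prec\eps g.
\end{equation}
The rest of the proof has four steps.

\medskip
\emph{Step 1: a common start.} Run the two processes independently until time $k_0$. Let $d_0$ be the least integer greater than $\max\{n_{k_0},n'_{k_0}\}$ such that $k_0-d_0$ is odd. By \eqref{ends} and \eqref{sizes}, the event $G=\{d_0<k_0\}$ has probability at least $\frac12$. From now on we work on $G$, and expectations are integrals over $G$.

Choose a piece $R_{k_0}$ with $|\chi|=k_0-d_0$ and one boundary component, of length $\Lambda_{k_0}$. Since $n_{k_0}\equiv k_0\pmod 2$, the number $d_0-n_{k_0}+1$ is even and positive. Attach this many steps to $R_{k_0}$, alternately splits and merges. We give all of them $\Delta=0$ except the last, whose output has length $L_{k_0}$. Then attach $n_{k_0}-1$ splits with $\Delta=0$, so as to obtain the boundary lengths of $S_{k_0}$. The result is a piece $\overline S_{k_0}\supset R_{k_0}$ with $|\chi|=k_0$. Construct $\overline S{}'_{k_0}\supset R_{k_0}$ in the same way. By Lemma \ref{unmatched},
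\begin{equation}\label{start}
u(\overline S_{k_0},R_{k_0})+u(\overline S{}'_{k_0},R_{k_0})\prec d_0+|L_{k_0}-\Lambda_{k_0}|+|L'_{k_0}-\Lambda_{k_0}|.
\end{equation}

Identify $\partial\overline S_{k_0}$ with $\partial S_{k_0}$ by an orientation preserving isometry. For $k\geq k_0$, let $\overline S_k$ be $S_k$ with $S_{k_0}$ replaced by $\overline S_{k_0}$. Steps, triples and the measures $\nu_\theta$ depend only on the boundary, so they are the same for $S_k$ and $\overline S_k$. Define $\overline S{}'_k$ similarly.

\medskip
\emph{Step 2: the coupling.} Let $k_0\leq k<k_1$, and suppose that we have a piece $R_k$ embedded in both $\overline S_k$ and $\overline S{}'_k$. Conditionally on everything so far, we join four couplings in a chain
\[P_k\ \longleftrightarrow\ w\ \longleftrightarrow\ w^*\ \longleftrightarrow\ w'\ \longleftrightarrow\ P'_k.\]
Here $w^*$ has law $\nu_{\theta_k}(R_k)$. The outer links are given by Proposition \ref{model}, with costs $\zeta_k,\zeta'_k$. The inner links are given by Proposition \ref{couple}, with costs $\xi_k,\xi'_k$. The steps $P_k$ and $P'_k$ have conditional laws $Q_k$ and $Q'_k$, so each process keeps its law.

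If none of the four exceptional events occurs, let $R_{k+1}$ be $R_k$ with the step of $w^*$ attached. By Lemma \ref{transfer}(3), it embeds in both $\overline S_{k+1}$ and $\overline S{}'_{k+1}$. Otherwise let $R_{k+1}=R_k$. After time $k_1$ the processes continue independently.

\medskip
\emph{Step 3: the discrepancy stays small.} Put $d_k=k-|\chi(R_k)|$ and
\[\Phi_k=u(\overline S_k,R_k)+u(\overline S{}'_k,R_k)+\omega_kd_k.\]
We claim that
\begin{equation}\label{incr}
\Phi_{k+1}-\Phi_k\prec\frac{\omega_k}{\Lambda_k}\,\Phi_k+\zeta_k+\zeta'_k+\xi_k+\xi'_k.
\end{equation}
The first term accounts for the change of $\omega_k$, since $|\omega_{k+1}-\omega_k|\prec\omega_k^2/\Lambda_k$. If no exceptional event occurs, then $d_{k+1}=d_k$ and \eqref{incr} follows from Lemma \ref{transfer}(3). Otherwise $d_{k+1}=d_k+1$, and by Lemma \ref{unmatched} the remaining increase is $O(\omega_k+|\Delta_k|+|\Delta'_k|)$. Two consecutive terms of the list $\Delta_k,z,z^*,z',\Delta'_k$ differ by $O(1)$ unless the link between them is exceptional. So $\omega_k+|\Delta_k|$ is at most $C$ times the cost of the first exceptional link, and $\omega_k+|\Delta'_k|$ is at most $C$ times the cost of the last one. This proves \eqref{incr}.

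By Proposition \ref{couple},
\[\E\xi_k\prec\frac{\omega_k}{\Lambda_k}\,\E\Phi_k+\frac{\omega_k^2}{\Lambda_k}\,\E n_k+\omega_k\,Q\{L_k<\tfrac12\Lambda_k\},\]
and similarly for $\xi'_k$. Combining this with \eqref{Lam}--\eqref{low} and Proposition \ref{model}, we find numbers $s_k\geq0$ such that
\[\E\Phi_{k+1}\leq\Big(1+C\frac{\omega_k}{\Lambda_k}\Big)\E\Phi_k+s_k,\qquad\sum_ks_k\prec\eps^{-4}\eta^{1/4}g.\]
By \eqref{ends} and \eqref{start}, $\E\Phi_{k_0}\prec\eps^{-4}\sqrt\eta\,g$. Since $1/\Lambda_k=\theta_{k-1}-\theta_k$,
\[\sum_{k\in I}\frac{\omega_k}{\Lambda_k}\prec\int_{\eps/2}^{\frac12-\eps/2}\omega(\theta)\,d\theta\prec\ln\frac1\eps.\]
Therefore $\E\Phi_{k_1}\prec\eps^{-C_1}\eta^{1/4}g$, with a universal constant $C_1$. We now fix $\alpha\leq\frac1{100}$ such that $(C_1+1)\alpha\leq\frac14$. Then $\E\Phi_{k_1}\prec\eps g$.

\medskip
\emph{Step 4: the common subsurface.} By Step 3, \eqref{ends} and \eqref{sizes}, there is an outcome in which $X\in\sA$, $X'\in\sB$, and the piece $R=R_{k_1}$ satisfies
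\[2\pi N-\Area(R)\prec\eps g,\qquad L(R)+L_{k_0}+L'_{k_0}\prec\eps g.\]
The closure of $\overline S_{k_1}\setminus\overline S_{k_0}$ is a subsurface of $X$ with geodesic boundary. Likewise, the closure of $\overline S{}'_{k_1}\setminus\overline S{}'_{k_0}$ is such a subsurface of $X'$. Let $U$ be the set of points of $R$ whose two images lie in these two subsurfaces. Then $U$ is compact and locally convex with piecewise geodesic boundary, and it embeds isometrically in both $X$ and $X'$. Moreover,
\[\Area(U)\geq\Area(R)-4\pi k_0,\qquad\length(\partial U)\leq L(R)+L_{k_0}+L'_{k_0}.\]

Let $U_0\subset U$ be the union of the convex cores of those components of $U$ which have negative Euler characteristic. It is a common subsurface of $X$ and $X'$, and $\length(\partial U_0)\leq\length(\partial U)$. Up to a set of zero area, $U\setminus U_0$ consists of disks, and of annuli between a closed geodesic and a component of $\partial U$. By the linear isoperimetric inequality its area is at most $\length(\partial U)$. Hence
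\[\df(X,X')\prec\eps g=\eta^\alpha g.\qedhere\]
\end{proof}

\section{Applications to Weil-Petersson distance}\label{s-wp}

In this section we first show that surfaces with small defect are close in $\sM_g$.

\begin{proposition}\label{wp}
For any $X,Y\in\sM_g$,
\[\dist_{wp}(X,Y)\prec\sqrt{\df(X,Y)}\,\big(\sqrt{\diam(Y)}+\ln g\big).\]
\end{proposition}
\begin{proof}
Let $R$ be a common subsurface, and let $s=\Area(X\setminus R)+\length(\partial R)$. We may assume $R\neq X$. Then $\partial R$ has $O(s)$ components.

We first make the two complements homeomorphic. Each point of $R$ is within $\diam(Y)$ of $\partial R$. Among the arcs dual to the cut locus of $\partial R$, we can therefore choose disjoint simple arcs, of length at most $2\diam(Y)$, which join the boundary components of each component of $R$ in a tree. Cut $R$ along them, discard the disks, and straighten the boundary. We get a common subsurface $R_1$, each of whose components has one boundary component, and
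\[\ell:=\length(\partial R_1)\prec s\,(1+\diam(Y)).\]
The complements of $R_1$ in $X$ and in $Y$ are connected. So they have the same type $(h,n)$, and $2h-2+n\prec s$.

Let $X_t$ be obtained from $X$ by grafting a flat cylinder of height $t$ along each component of $\partial R_1$. The velocity of this path is represented by a Beltrami differential of modulus $O(1/t)$, supported on the middle halves of the cylinders. There the hyperbolic metric of $X_t$ is at most the flat metric \cite{Tan97}. By the Schwarz lemma for the cylinders, it is also at most $C/t$ times the flat metric. The Weil-Petersson norm is at most the $L^2$-norm of any representative. So the path has length at most
\[C\int_0^\infty\frac1t\sqrt{t\ell}\,\min\{1,t^{-1}\}\,dt\prec\sqrt\ell.\]
It converges to the noded surface obtained by attaching half-infinite cylinders to the components of $X\setminus\partial R_1$.

Do the same for $Y$. The two limits lie in one stratum, and the components which come from $R_1$ agree. By \eqref{diam}, their distance is $O(\sqrt s\ln g)$. Adding the three lengths proves the proposition.
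\end{proof}

\begin{proof}[Proof of Theorem \ref{levy}]
By \eqref{diam} we may assume that $g$ is large. By \eqref{typ}, the set
\[\sB=\{Y;\ f(Y)\leq\med f\ \text{ and }\ \diam(Y)\leq C\ln g\}\]
has probability at least $\frac14$. Suppose that $\sA=\{f\geq\med f+t\}$ has probability at least $e^{-\eta g}$. Theorem \ref{main} and Proposition \ref{wp} give $X\in\sA$ and $Y\in\sB$ with
\[t\leq\dist_{wp}(X,Y)\prec\eta^{\alpha/2}\sqrt g\ln g.\]
The same argument applies to $-f$. For the last assertion take $\eta=g^{-1/1000}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{two}]
We may assume that $g$ is large. Let $\phi(X)$ be the median of $\dist_{wp}(X,\cdot)$. Then $\phi$ is $1$-Lipschitz, and we set $D_g=\med\phi$. The estimate follows by applying Theorem \ref{levy} to $\dist_{wp}(X,\cdot)$ and to $\phi$. By \eqref{diam}, $D_g\prec\sqrt g\ln g$.

For the lower bound we use two facts from \cite[Section 1]{Wu26}. First, the thick part $\{\ell_{sys}\geq1\}$ has probability at least $\frac13$. Second, its intersection with a ball of radius $r$ centered at a thick point has volume at most $\exp(Cg+C\sqrt g\,r)$. By Fubini's theorem, one such intersection with $r=D_g+\sqrt g$ has probability at least $\frac14$. Since $\ln V_g\asymp g\ln g$, we get $\sqrt g\ln g\prec D_g$.
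\end{proof}

\section{Application to Cheeger constants}\label{s-ch}

The defect does not control small domains, so we first exclude them. The argument is the one of \cite[Section 4]{Mir13}.

\begin{lemma}\label{small}
There is a universal $v>0$ such that, with probability tending to $1$, every domain $\Omega\subset X$ with $\Area(\Omega)\leq vg$ satisfies $\length(\partial\Omega)\geq\frac34\Area(\Omega)$.
\end{lemma}
\begin{proof}
By \eqref{typ} we may assume $h(X)\geq\frac1{20}$. Suppose that $\Omega$ violates the inequality. Straightening its boundary does not increase the length. By the linear isoperimetric inequality, it changes the area by at most $\length(\partial\Omega)$. So some component $\Sigma$ of the resulting subsurface satisfies $\length(\partial\Sigma)\leq3\Area(\Sigma)\prec vg$.

The components of $X\setminus\Sigma$ which have at most half the area of $X$ have total area at most $20\length(\partial\Sigma)$. Add them to $\Sigma$. If $v$ is small, we obtain a connected subsurface with connected complement. It has $|\chi|=k$ for some $1\leq k\prec vg$, and its boundary length is at most $\ell=6\pi k$.

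By Mirzakhani's integration formula \cite{Mir07}, \eqref{vol} and \eqref{vol2}, the expected number of such subsurfaces with a given $k$ is at most
\[C\binom Nk^{-1}\sum_{n\geq1}\ \int_{x_1+\dots+x_n\leq\ell}e^{\sum x_i}\prod x_i\,dx_i\prec\Big(\frac kN\Big)^ke^{2\ell}=\Big(\frac{e^{12\pi}k}N\Big)^k.\]
If $v$ is small enough, the sum of these bounds over $1\leq k\leq Cvg$ tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cheeger}]
Let $\mathcal G\subset\sM_g$ be the set where the conclusion of Lemma \ref{small} holds, and let $\eta=g^{-1/1000}$. Suppose that $X\in\mathcal G$ and $\df(X,Y)\prec\eta^\alpha g$, and let $R$ be a common subsurface which realizes this bound.

By \cite{BCP22}, $h(X)<\frac34$ for large $g$. So a domain $\Omega$ which nearly realizes $h(X)$ has area at least $vg$. The image of $\Omega\cap R$ in $Y$ has area between $\Area(\Omega)-C\eta^\alpha g$ and $\Area(\Omega)$. Its boundary length is at most $\length(\partial\Omega)+C\eta^\alpha g$. Hence
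\[h(Y)\leq h(X)+C\eta^\alpha.\]

Now apply Theorem \ref{main} to the sets $\mathcal G\cap\{h\leq h_g\}$ and $\{h\geq h_g+t\}$, and to the sets $\mathcal G\cap\{h\leq h_g-t\}$ and $\{h\geq h_g\}$. If $t$ is a large multiple of $\eta^\alpha$, we conclude that
\[\Prob\{|h-h_g|\geq t\}\leq2e^{-\eta g}+\Prob(\sM_g\setminus\mathcal G).\]
The right hand side tends to $0$, which proves the theorem for any $c<\alpha/1000$.
\end{proof}

\end{document}
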